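\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{mainThm}{Theorem}
\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Lem}[subsubsection]{Lemma}
\newtheorem{Prop}[subsubsection]{Proposition}
\newtheorem{Cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[subsubsection]{Remark}
\newtheorem{Assump}[subsubsection]{Assumption}
\newtheorem{Question}[subsubsection]{Question}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fp}{\mathbb{F}_p}
\newcommand{\fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\Fbar}{\overline{F}}
\newcommand{\Lbar}{\overline{L}}
\newcommand{\kbar}{\overline{\kappa}}
\newcommand{\QZ}{\Q_\ell/\Z_\ell}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Jac}{\operatorname{Jac}}
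\newcommand{\End}{\operatorname{End}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\spe}{\operatorname{sp}}

\title{Chow groups of abelian threefolds modulo the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a very general principally polarised abelian threefold in characteristic $p>0$. We prove that $\CH^2(A)/\ell$ is infinite for every prime $\ell$, including $\ell=p$. We also show that $\CH^2(A)/p$ is infinite for certain ordinary abelian threefolds over the algebraic closure of $\fp(t)$, the smallest algebraically closed field over which this can happen. The proof bounds torsion cycles using the irreducibility of the Igusa tower, and produces non-divisible cycles from the self-isogenies of a closed fibre.
\end{abstract}

\maketitle

\section{Introduction}

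Let $Y$ be a smooth projective variety over an algebraically closed field and let $\ell$ be a prime number. Divisors and zero-cycles on $Y$ form finite groups modulo $\ell$, because algebraically trivial cycles are divisible. The first case in which finiteness can fail is therefore that of one-cycles on a threefold. Schoen \cite{Schoen} showed that it does fail in characteristic zero, building on work of Bloch--Esnault \cite{BE}.

The basic example is a very general principally polarised complex abelian threefold $A$. Ceresa \cite{Ceresa} found a non-trivial class in its Griffiths group, and Nori \cite{Nori} proved that this group has infinite rank. Rosenschon--Srinivas \cite{RS} showed that $\CH^2(A)/\ell$ is infinite for almost all $\ell$, and Totaro \cite{Totaro} showed it for all $\ell$. These arguments use the $\ell$-adic Hodge theory of a reduction of $A$ to characteristic $\ell$, which has no counterpart over a field of characteristic $p$. In this paper we settle the problem in characteristic $p$ for all $\ell$. The main case is $\ell=p$.

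\subsection{Main results}
Fix a prime $p$; we allow $p=2$. A principally polarised abelian threefold over an algebraically closed field of characteristic $p$ is \emph{very general} if it lies over the generic point of the moduli space $\mathcal{A}_{3,\fp}$. Such a threefold is ordinary.

\begin{mainThm}\label{Thm:Generic}
Let $A$ be a very general principally polarised abelian threefold over an algebraically closed field of characteristic $p$. Then $\CH^2(A)/\ell$ is infinite for every prime $\ell$, including $\ell=p$.
\end{mainThm}

The field in Theorem \ref{Thm:Generic} has transcendence degree at least six. One parameter is in fact enough.

\begin{mainThm}\label{Thm:Global}
Let $\Sigma$ be a finite set of primes, which may contain $p$. There is a smooth plane quartic over $F=\fp(t)$, with ordinary Jacobian $J$, such that $\CH^2(J_{\Fbar})/\ell$ is infinite for all $\ell\in\Sigma$.
\end{mainThm}

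The proof applies to every quartic whose coefficients satisfy certain open conditions at finitely many places of $F$.

\begin{Rem}
The field in Theorem \ref{Thm:Global} cannot be made smaller. If $A$ is an abelian threefold over $\fpbar$, then $\CH^2(A)$ is finitely generated modulo torsion by Soul\'e \cite{Soule}. If $A$ is ordinary, then the $\ell$-primary torsion is of cofinite type for all $\ell$, see Section \ref{Sec:Cohomology}. Hence $\CH^2(A)/\ell$ is finite.
\end{Rem}

\begin{Cor}\label{Cor:Intro}
Let $A$ be as in Theorem \ref{Thm:Generic}, or let $A=J_{\Fbar}$ be as in Theorem \ref{Thm:Global} with $p\in\Sigma$.
\begin{enumerate}
\item Let $\operatorname{Griff}^2(A)$ be the group of numerically trivial one-cycles modulo algebraic equivalence. Then $(\operatorname{Griff}^2(A)/\mathrm{torsion})/p$ is infinite.
\item The unramified cohomology group $H^3_{\mathrm{nr}}(A,\Z/p(2))$ is infinite.
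\item If $E$ is an elliptic curve and $d\ge3$, then $\CH^i(A\times E^{d-3})/p$ is infinite for $2\le i\le d-1$.
\end{enumerate}
\end{Cor}

Fakhruddin \cite{Fakhruddin} gave a proof of Ceresa's theorem by degeneration which is valid in positive characteristic. Results with rational coefficients do not bear on Theorem \ref{Thm:Generic}, since a group of infinite rank can be divisible. The characteristic zero analogues of Theorem \ref{Thm:Global} are the examples over $\overline{\Q}$ of Schoen \cite{Schoen} and Scavia \cite{Scavia}. We know of no earlier result of this kind for abelian varieties with $\ell$ equal to the characteristic.

\begin{Rem}
We do not obtain a single curve over $\fp(t)$ that works for all primes at once, and our method says nothing about non-ordinary threefolds.
\end{Rem}

\subsection{Strategy}
\subsubsection{Setup}
Let $J$ be the Jacobian of a plane quartic over a field $F$, and fix an auxiliary prime $q\neq p,\ell$. Each self-dual lattice $\Lambda$ in the rational $q$-adic Tate module of $J$ defines a principally polarised threefold $J_\Lambda$ isogenous to $J$. Usually $J_\Lambda$ is a quadratic twist of a Jacobian. Its Ceresa cycle then gives a class $c_\Lambda\in\CH^2(J_{\Fbar})/\ell^n$, on which the stabiliser of $\Lambda$ in the Galois group acts through the twisting character. The use of these classes and their signs is due to Nori \cite{Nori}, and was adapted to finite coefficients in \cite{RS,Totaro}.

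\subsubsection{Outline of the proof}
In Section \ref{Sec:Torsion} we show that the $\ell$-primary torsion of $\CH^2(J_{\Fbar})$ comes from divisors, up to an exponent that does not depend on $J$. The torsion is controlled by a Galois-stable subgroup of $H^3(J_{\Fbar},\QZ(2))$ whose elements die in the function field. When the monodromy is maximal, one class that survives in the function field suffices to bound this subgroup. For $\ell=p$ the monodromy in question is that of the Igusa tower. We find the surviving class by degenerating $J$, an idea that goes back to Gabber \cite[Appendix]{CT}; see also \cite{Diaz}.

In Section \ref{Sec:Ceresa} we deduce that a Ceresa cycle is not highly divisible if the curve has a suitable reduction of compact type over a finite field. The principle that bounds on torsion give non-divisibility is that of \cite{BE}, and reduction to finite fields is used to detect Ceresa cycles in \cite{BST}. Our version takes place entirely in Chow groups, so no $p$-adic Abel--Jacobi map is needed.

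Over a global field the threefolds $J_\Lambda$ are not conjugate to $J$, so it is not formal that they inherit this property. We use the self-isogenies of the closed fibre to find infinitely many $J_\Lambda$ which are very close to $J$ at the given place. Stabilisers of closed points are used in a similar way by Chai \cite{Chai} for Hecke orbits and by Hida \cite{Hida} for Igusa towers.

In Section \ref{Sec:Signs} we apply the same device at a supersingular place, where the self-isogenies form a lattice in $\Sp_6(\Q_q)$. By mixing, one fixed inertia element acts with both signs within every large Galois orbit of lattices. In Section \ref{Sec:Main} we show that this is incompatible with the finiteness of $\CH^2(J_{\Fbar})/\ell$.

\section{Jacobians and isogenies}\label{Sec:Prelim}

This section collects what we need about the Torelli map in genus three and about Hecke translates.

\subsection{Conventions}
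All fields have characteristic $p$. For a field $F$ with algebraic closure $\Fbar$ we put $\Gamma_F=\operatorname{Aut}(\Fbar/F)$. This is the absolute Galois group of $F$, and it acts with open stabilisers on $\CH^2(Y_{\Fbar})$ for every variety $Y$ over $F$.

A \emph{local field} is a field $L=\kappa(\!(\varpi)\!)$ with $\kappa$ finite, and $\OO_L$ is its ring of integers. A \emph{place} of $F$ will mean an embedding of $F$ into a local field $L$. We always extend it to algebraic closures, which gives a map $\Gamma_L\to\Gamma_F$. We will use that smooth morphisms are open on $L$-points, and that the fibres of a finite \'etale cover over $L$-points are locally constant as $\Gamma_L$-sets.

\subsection{The Torelli double cover}\label{Sec:Torelli}
Fix a prime $q\ne p$ and an integer $m\ge3$ prime to $pq$. Let $X$ be the moduli space over $\fp(\mu_m)$ of principally polarised abelian threefolds with symplectic level $m$ structure. We call a principally polarised threefold \emph{quartic} if it is geometrically the Jacobian of a smooth non-hyperelliptic curve.

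We recall the following from \cite{OU,OS} and Serre's appendix to \cite{Lauter}. The quartic threefolds form an open subset $U\subset X$, whose complement consists of hyperelliptic Jacobians and of products. If $\widetilde U$ is the moduli space of non-hyperelliptic curves of genus three with level $m$ structure, then $\widetilde U\to U$ is an \'etale double cover. A quartic threefold $A$ over a field $F$ is the twist of $\Jac(C)$ by a character
\[
\varepsilon_A:\Gamma_F\to\{\pm1\},
\]
for a curve $C$ over $F$, and the pair $(C,\varepsilon_A)$ is determined by $A$. If $A$ is given by a point of $U(F)$, then $\varepsilon_A$ is the character of the fibre of $\widetilde U\to U$.

\begin{Lem}\label{Lem:Branch}
The complement $X\setminus U$ has pure codimension one, and each of its components surjects onto its image in $\mathcal{A}_3$. The cover $\widetilde U\to U$ is ramified along every component.
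\end{Lem}
\begin{proof}
The coarse moduli space of smooth plane quartics is affine, being a quotient of the complement of the discriminant by a reductive group. So $\widetilde U$ and $U$ are affine, and $X\setminus U$ has pure codimension one. The locus of products has codimension two. Hence the generic points of $X\setminus U$ lie over the generic point of the hyperelliptic locus, which is irreducible.

Away from the locus of products, the moduli space of all smooth curves of genus three with level $m$ structure is normal and finite over $X$. It is therefore the normalisation of this open subset in $\widetilde U$. It has only one geometric point over a hyperelliptic Jacobian, so it is not \'etale there.
\end{proof}

\subsubsection{The Ceresa cycle}
For a smooth curve $C$ of genus three over $F$, define $j:C\to\Jac(C)$ by $j(x)=[4x-K_C]$, and put
\[
z_C=j_*[C]-(-j)_*[C]\in\CH^2(\Jac(C)_{\Fbar}).
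\]
This class involves no choices, so it is fixed by $\Gamma_F$ and by the automorphisms of $C_{\Fbar}$. It satisfies $[-1]^*z_C=-z_C$. A quartic threefold $A$ over $F$ thus carries a class $z_A\in\CH^2(A_{\Fbar})$, well defined up to sign, such that
\begin{equation}\label{Eq:Sign}
\sigma z_A=\varepsilon_A(\sigma)z_A\qquad\text{for }\sigma\in\Gamma_F.
\end{equation}

\subsection{Hecke translates}\label{Sec:Hecke}
Let $A$ be a principally polarised threefold over $F$. By a \emph{lattice} we mean a self-dual $\Z_q$-lattice in $V_qA$. The group $\Sp(V_qA)$ acts transitively on lattices, and $\Gamma_F$ also acts on them. We write $\Lambda_0=T_qA$.

A lattice $\Lambda$ determines a principally polarised threefold $A_\Lambda$ with a $q$-power quasi-isogeny $f_\Lambda:A_\Lambda\to A$, which respects the polarisations and maps $T_qA_\Lambda$ onto $\Lambda$. Both are defined over the finite separable extension of $F$ cut out by the stabiliser of $\Lambda$. A level $m$ structure on $A$ induces one on $A_\Lambda$.

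\begin{Lem}\label{Lem:Move}
Let $A$ be the threefold at a geometric generic point of $X\setminus U$. Then $A_\Lambda$ is quartic for some lattice $\Lambda$.
\end{Lem}
\begin{proof}
Otherwise, by Lemma \ref{Lem:Branch}, the image of $X\setminus U$ in $\mathcal{A}_3$ is stable under the Hecke correspondences coming from $\Sp_6(\Q_q)$. This proper closed subset contains the cube of an ordinary elliptic curve. But the $q$-power Hecke orbit of an ordinary point is Zariski dense, by Chai \cite{Chai}.
\end{proof}

\subsubsection{Self-isogenies of a closed fibre}
Let $L$ be a local field with residue field $\kappa$. Let $A\in X(\OO_L)$ have special fibre $A_0$, and put
\[
\Delta(A_0)=\{\delta\in\End_\kappa(A_0)[1/q]\;:\;\delta^\dagger\delta=1\},
\]
where $\dagger$ is the Rosati involution. This group acts on $V_qA=V_qA_0$ and commutes with $\Gamma_L$. The stabiliser of a lattice in $\Delta(A_0)$ is finite.

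\begin{Lem}\label{Lem:Stabiliser}
Let $\Lambda$ be a $\Gamma_L$-stable lattice and let $\Omega\subset X(L)$ be a neighbourhood of $A_\Lambda$. There is a subgroup $\Delta'\subset\Delta(A_0)$ of finite index such that $A_{\delta\Lambda}\in\Omega$ for all $\delta\in\Delta'$.
\end{Lem}
\begin{proof}
Choose $r$ such that $\Omega$ contains all points of $X(\OO_L)$ congruent to $A_\Lambda$ modulo $\varpi^r$. By Drinfeld's rigidity lemma \cite[Lemma 1.1.3]{Katz}, there is an $s$ such that every element of $p^s\End_\kappa(A_0)$ lifts uniquely to an endomorphism of $A$ modulo $\varpi^r$. Let $\Delta'$ consist of the $\delta$ that are congruent to $1$ modulo $mp^s\End_\kappa(A_0)[1/q]$.

An element $\delta\in\Delta'$ lifts, as does its inverse, to a $q$-power quasi-isogeny of $A$ modulo $\varpi^r$. The lift preserves the polarisation and the level structure. The $q$-power quasi-isogeny $f_{\delta\Lambda}^{-1}\circ\delta\circ f_\Lambda$ is bijective on $q$-adic Tate modules, so it is an isomorphism from $A_\Lambda$ to $A_{\delta\Lambda}$ modulo $\varpi^r$.
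\end{proof}

\section{Monodromy and torsion cycles}\label{Sec:Torsion}

Let $\ell$ be any prime and let $A$ be a principally polarised abelian threefold over $F$. Let $\theta\in\CH^1(A_{\Fbar})$ represent the polarisation, and put
\[
\mathcal{T}_\ell(A)=\CH^2(A_{\Fbar})[\ell^\infty]\,\big/\,\theta\cdot\Pic^0(A_{\Fbar})[\ell^\infty].
\]
Since $\Pic^0$ is divisible, the product of one of its elements with a torsion class is zero. So $\mathcal{T}_\ell(A)$ does not depend on the choice of $\theta$. We will bound its exponent.

\subsection{Cohomology in weight two}\label{Sec:Cohomology}
We write $\Z/\ell^n(r)$ for the \'etale sheaf $\mu_{\ell^n}^{\otimes r}$ if $\ell\ne p$, and for the shifted logarithmic de Rham--Witt sheaf $W_n\Omega^r_{\log}[-r]$ if $\ell=p$. In both cases $H^1(-,\Z/\ell^n(1))$ classifies $\mu_{\ell^n}$-torsors for the flat topology. \textbf{In this section $A$ is ordinary.}

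\subsubsection{}
Let $T=\varprojlim A[\ell^n](\Fbar)$. It has rank six if $\ell\ne p$ and rank three if $\ell=p$. The groups $H^i(A_{\Fbar},\Z_\ell(r))$ are free of finite rank, and cup product gives
\[
M:=H^3(A_{\Fbar},\Z_\ell(2))=
\begin{cases}
(\wedge^3T^\vee)(2)&\text{if }\ell\ne p,\\
T^\vee\otimes\wedge^2T&\text{if }\ell=p.
\end{cases}
\]
For $\ell=p$ this holds because the crystalline cohomology of $A_{\Fbar}$ is an exterior algebra, and because $H^i(A_{\Fbar},\Z_p(r))\otimes W(\Fbar)$ is its direct summand of degree $i$ and slope $r$; see \cite[\S7]{BK} and \cite[IV.4]{IR}. We have used the polarisation to identify $H^1(A_{\Fbar},\Z_p(1))$ with $T$. It follows that
\[
H:=H^3(A_{\Fbar},\QZ(2))=M\otimes\QZ .
\]

\subsubsection{}\label{Sec:Motivic}
The map from motivic cohomology $H^3_{\mathcal M}(A_{\Fbar},\QZ(2))$ to $H$ is injective. This follows from the Merkurjev--Suslin theorem for $\ell\ne p$ and from \cite{GL} for $\ell=p$; see \cite{Kahn} for a uniform account. Let $N\subset H$ be the image. It has the following properties.
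\begin{enumerate}
\item It is stable under $\Gamma_F$.
\item It maps to zero in $H^3(\Fbar(A),\QZ(2))$, because the motivic cohomology of a field vanishes in degrees above the weight.
\item The Bockstein map is a surjection $N\to\CH^2(A_{\Fbar})[\ell^\infty]$.
\item It contains $\theta\cup H^1(A_{\Fbar},\QZ(1))$, and the Bockstein map sends this subgroup onto $\theta\cdot\Pic^0(A_{\Fbar})[\ell^\infty]$.
\end{enumerate}
In particular $\CH^2(A_{\Fbar})[\ell^\infty]$ is of cofinite type.

\subsubsection{}\label{Sec:Kato}
For a field $K$ put $H^i(K)=H^i(K,\QZ(i-1))$. Suppose that $K$ is complete for a discrete valuation, with residue field $k$ and uniformiser $\pi$. Kato \cite[Theorem 3]{Kato} constructs, for all $\ell$, a map $\iota:H^i(k)\to H^i(K)$. It sends $\chi\cup\{u_1,\dots,u_{i-1}\}$ to the product of the unramified lift of $\chi$ with the symbol of any lifts of the $u_j$. He proves that
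\[
H^i(k)\oplus H^{i-1}(k)\to H^i(K),\qquad(\alpha,\beta)\mapsto\iota(\alpha)+\iota(\beta)\cup\{\pi\}
\]
is injective.

\subsection{A class that survives in the function field}

\begin{Assump}\label{A:Toric}
There is a place $F\to L$ at which $A$ has semi-abelian reduction, with geometric special fibre an extension of an ordinary elliptic curve by $\mathbb{G}_m^2$.
\end{Assump}

\begin{Lem}\label{Lem:Survive}
If Assumption \ref{A:Toric} holds, then $N$ does not contain $H[\ell]$.
\end{Lem}
\begin{proof}
Let $\mathcal{G}$ be the semi-abelian model over $\OO_L$, with special fibre
\[
0\to\mathbb{G}_m^2\to\mathcal{G}_0\to E\to0.
\]
We are free to replace $L$ by a finite extension. Let $\mathcal{G}[\ell]^{\mathrm f}$ be the finite part of the quasi-finite flat group scheme $\mathcal{G}[\ell]$; its special fibre is $\mathcal{G}_0[\ell]$. Choose homomorphisms
\[
\varphi_0:\mathcal{G}_0[\ell]\to E[\ell]\twoheadrightarrow\Z/\ell,\qquad\varphi_1,\varphi_2:\mathcal{G}_0[\ell]\to\mu_\ell,
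\]
where $\varphi_1,\varphi_2$ extend the two projections of $\mu_\ell^2$. The first exists because $E$ is ordinary.

After enlarging $L$, all three lift to $\mathcal{G}[\ell]^{\mathrm f}$. For $\varphi_0$ this holds because the target is \'etale. The other two are points of the Cartier dual, which is finite flat over $\OO_L$. The group scheme $A[\ell]_{\Lbar}$ is a sum of copies of $\Z/\ell$ and $\mu_\ell$, so the generic fibres of the lifts extend to it. The extensions are defined over $\Fbar$. Pushing out the $A[\ell]$-torsor $[\ell]:A\to A$ along them gives classes
\[
\chi\in H^1(A_{\Fbar},\Z/\ell),\qquad\beta_1,\beta_2\in H^1(A_{\Fbar},\Z/\ell(1)).
\]
Let $\alpha\in H[\ell]$ be the image of $\chi\cup\beta_1\cup\beta_2$. If $\alpha\in N$, then by \ref{Sec:Motivic}(2) we may enlarge $L$ so that everything is defined over $L$ and $\alpha$ vanishes in $H^3(L(A))$. We show that this is impossible.

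Let $R$ be the completed local ring of $\mathcal{G}$ at the generic point of $\mathcal{G}_0$. It is a discrete valuation ring whose fraction field $K$ contains $L(A)$. Consider the fibre of $[\ell]:\mathcal{G}\to\mathcal{G}$ over $\operatorname{Spec}R$. Its finite part is a $\mathcal{G}[\ell]^{\mathrm f}$-torsor over $R$, which induces our $A[\ell]$-torsor over $K$. Hence $\chi,\beta_1,\beta_2$ extend over $R$. Their reductions $\bar\chi,\bar\beta_1,\bar\beta_2$ are the pushouts of $[\ell]:\mathcal{G}_0\to\mathcal{G}_0$ along $\varphi_0,\varphi_1,\varphi_2$. The image of $\alpha$ in $H^3(K)$ is $\iota(\bar\chi\cup\bar\beta_1\cup\bar\beta_2)$. By \ref{Sec:Kato} it is enough to show that $\bar\chi\cup\bar\beta_1\cup\bar\beta_2$ is non-zero over $\kbar(\mathcal{G}_0)$.

Put $k=\kbar(E)$. The generic fibre of $\mathcal{G}_{0,\kbar}\to E_{\kbar}$ is a trivial $\mathbb{G}_m^2$-torsor, with coordinates $x_1,x_2$. On it $\bar\beta_i$ is the Kummer class of a unit. As $\bar\beta_i$ comes from a group extension whose restriction to $\mathbb{G}_m^2$ is the Kummer torsor of the $i$-th coordinate, we can take this unit to be $c_ix_i$ with $c_i\in k^\times$. After rescaling the coordinates, our class is $\bar\chi\cup\{x_1,x_2\}$. Here $\bar\chi\in H^1(k)$ is non-zero, since it comes from a connected \'etale cover of $E_{\kbar}$. Two applications of \ref{Sec:Kato} show that the class is non-zero over $k(\!(x_1)\!)(\!(x_2)\!)$.
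\end{proof}

\subsection{The bound on torsion}\label{Sec:Bound}
Put $G_\ell=\Sp(T)\simeq\Sp_6(\Z_\ell)$ if $\ell\ne p$, and $G_p=\SL(T)\simeq\SL_3(\Z_p)$. As a representation of $G_\ell$, the space $M\otimes\Q_\ell$ is a sum of two absolutely irreducible pieces. Their dimensions are $6$ and $14$ if $\ell\ne p$, and $3$ and $6$ if $\ell=p$. Let $M'$ be the intersection of $M$ with the smaller piece, and let $P=M/M'$.

By Burnside's theorem there is a smallest integer $e\ge0$ such that the image of $\Z_\ell[G_\ell]$ in $\End(P)$ contains $\ell^e\End(P)$. \textbf{The integer $e$ depends only on $\ell$ and $p$, and we keep this notation from now on.}

\begin{Assump}\label{A:Monodromy}
The image of $\Gamma_F$ in $\GL(T)$ contains $G_\ell$.
\end{Assump}

\begin{Prop}\label{Prop:Torsion}
If Assumptions \ref{A:Toric} and \ref{A:Monodromy} hold, then $\ell^e$ kills $\mathcal{T}_\ell(A)$. If $q\neq\ell$, then it also kills $\mathcal{T}_\ell(A_\Lambda)$ for every lattice $\Lambda$.
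\end{Prop}
\begin{proof}
Cup product with $\theta$ is an injective $\Gamma_F$-equivariant map $H^1(A_{\Fbar},\Z_\ell(1))\to M$. Comparing ranks, we see that its image has finite index in $M'$. Therefore $\theta\cup H^1(A_{\Fbar},\QZ(1))=M'\otimes\QZ$. By \ref{Sec:Motivic}, the group $\mathcal{T}_\ell(A)$ is a quotient of
\[
\overline N=N/(M'\otimes\QZ)\subset P\otimes\QZ,
\]
and $\overline N$ is stable under $\ell^e\End(P)$. If $\overline N$ had an element of order $\ell^{e+1}$, it would contain all the $\ell$-torsion of $P\otimes\QZ$. Then $N$ would contain $H[\ell]$, contrary to Lemma \ref{Lem:Survive}.

For the second claim, choose an isogeny $f:A\to A_\Lambda$ of $q$-power degree which pulls back the polarisation $\theta_\Lambda$ to a power of $q$ times $\theta$. The map $f_*$ is surjective on $\ell$-primary torsion, since $f_*f^*=\deg f$. Every element of $\theta\cdot\Pic^0(A_{\Fbar})[\ell^\infty]$ has the form $f^*(\theta_\Lambda\cdot\alpha)$ with $\alpha$ an $\ell$-primary torsion divisor class. So $f_*$ induces a surjection $\mathcal{T}_\ell(A)\to\mathcal{T}_\ell(A_\Lambda)$.
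\end{proof}

\begin{Rem}
If $\ell=p$ is odd, then $P/p$ is the symmetric square of $T^\vee/p$, which is absolutely irreducible. So $e=0$, and the proposition says that $\CH^2(A_{\Fbar})[p^\infty]=\theta\cdot\Pic^0(A_{\Fbar})[p^\infty]$.
\end{Rem}

\section{Non-divisible Ceresa cycles}\label{Sec:Ceresa}

Let $C$ be a smooth plane quartic over $F$, with Jacobian $J$. We now bound the divisibility of $z_C$ in terms of one reduction of $C$, and then do the same for infinitely many Hecke translates of $J$.

\subsection{One-cycles on a product}\label{Sec:Product}
Let $\kappa$ be a finite field. Let $E$ be an elliptic curve over $\kappa$, and let $D$ be a curve of genus two over $\kappa$ with a Weierstrass point $w\in D(\kappa)$. Put $B=\Jac(D)$, and let $\Theta\subset B$ be the image of $x\mapsto[x-w]$. On $J_0=E\times B$ we have the symmetric divisor classes
\[
\theta_0=[0\times B]+[E\times\Theta],\qquad\xi=[0\times B]-[E\times\Theta].
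\]
Define a $\Gamma_\kappa$-equivariant homomorphism
\[
a:\CH^2(J_{0,\kbar})\to B(\kbar),\qquad a(Z)=\operatorname{sum}\bigl(\mathrm{pr}_{B*}(Z\cdot\xi)\bigr),
\]
where $\operatorname{sum}$ adds up a zero-cycle in the group $B$.

\begin{Lem}\label{Lem:Compute}
The map $a$ has the following properties.
\begin{enumerate}
\item $a([r]_*Z)=r^3a(Z)$ for every non-zero integer $r$.
\item $a(\theta_0\cdot\alpha)=0$ for all $\alpha\in\Pic^0(J_{0,\kbar})$.
\item $a\bigl([E\times b]+[c\times(\Theta+b')]\bigr)=b-b'$ for all $c\in E(\kbar)$ and $b,b'\in B(\kbar)$.
\end{enumerate}
\end{Lem}
\begin{proof}
Part (1) follows from the projection formula and $[r]^*\xi=r^2\xi$. For (2), the class $\theta_0\cdot\xi=-[E\times\Theta]^2$ is a combination of fibres of $\mathrm{pr}_B$, and $\alpha$ has degree zero on each fibre.

For (3), a line bundle pulled back from one factor is trivial on the fibres of the projection to that factor. The left-hand side is therefore $b-\operatorname{sum}(\Theta\cdot(\Theta+b'))$. For general $b'=[u-w]+[v-w]$, the curves $\Theta$ and $\Theta+b'$ meet in the two points $[u-w]$ and $[v-w]$, whose sum is $b'$. The sum depends algebraically on $b'$, so it equals $b'$ in all cases.
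\end{proof}

\subsection{Specialisation}

\begin{Assump}\label{A:Compact}
There is a place $F\to L$, with residue field $\kappa$, such that $C$ has a stable model over $\OO_L$ whose special fibre $C_0$ is of the following form. It is obtained from curves $E$ and $D$ as in Section \ref{Sec:Product} by gluing $0\in E$ to a point $y\in D(\kappa)$. The curve $E$ is supersingular, and the order of $256\,\ell^e[y-w]\in B(\kappa)$ is divisible by $\ell$.
\end{Assump}

\begin{Prop}\label{Prop:NonDivisible}
Suppose that Assumption \ref{A:Compact} holds and that $\ell^e$ kills $\mathcal{T}_\ell(J)$. Let $\ell^n$ be the order of the $\ell$-primary part of $B(\kappa)$. Then $2z_C\notin\ell^n\CH^2(J_{\Fbar})$.
\end{Prop}
\begin{proof}
The Jacobian $J$ has good reduction $J_0=E\times B$, with polarisation $\theta_0$. Let
\[
\spe:\CH^*(J_{\Fbar})\to\CH^*(J_{\Lbar})\to\CH^*(J_{0,\kbar})
\]
be the specialisation map \cite[\S20.3]{Fulton}. It is a $\Gamma_L$-equivariant ring homomorphism and commutes with proper pushforward.

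Over $\Fbar$ we can write $j=[4]\circ i$, where $i$ is a translate of an Abel--Jacobi embedding. Over a finite extension of $L$, the map $i$ extends to a regular semistable model of $C$. On the special fibre it contracts the rational components, and it restricts on $E$ and on $D$ to translates of their embeddings into the two factors of $J_0$. Thus
\[
\spe(i_*[C])=[E\times b]+[c\times(\Theta+b')]
\]
for some $b,b',c$. The points $0\in E$ and $y\in D$ have the same image, so $b=b'+[y-w]$. Parts (1) and (3) of Lemma \ref{Lem:Compute} now give
\[
a(\spe z_C)=(4^3-(-4)^3)[y-w]=128[y-w].
\]

Suppose that $2z_C=\ell^n\zeta$, and put $u=\ell^ea(\spe\zeta)\in B(\kbar)$. For $\sigma\in\Gamma_L$, the class $\sigma\zeta-\zeta$ is killed by $\ell^n$. Hence $\ell^e(\sigma\zeta-\zeta)=\theta\cdot\alpha$ for a torsion divisor class $\alpha$. This specialises to $\theta_0\cdot\spe\alpha$, so $\sigma u=u$ by Lemma \ref{Lem:Compute}(2). Therefore $u\in B(\kappa)$, and $\ell^nu$ has order prime to $\ell$. But $\ell^nu=256\,\ell^e[y-w]$, a contradiction.
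\end{proof}

\subsection{Infinitely many translates}\label{Sec:Classes}
\textbf{From now on $q\ne\ell$.} We call a lattice $\Lambda\subset V_qJ$ \emph{quartic} if $J_\Lambda$ is quartic, and we then write $\varepsilon_\Lambda$ for $\varepsilon_{J_\Lambda}$. Let $\pi_\Lambda:J\to J_\Lambda$ be the isogeny $q^rf_\Lambda^{-1}$ with $r$ minimal. For a given $n$, put
\[
c_\Lambda=\pi_\Lambda^*z_{J_\Lambda}\in\CH^2(J_{\Fbar})/\ell^n .
\]
By transport of structure and \eqref{Eq:Sign}, we have for $\gamma\in\Gamma_F$
\begin{equation}\label{Eq:Equivariance}
\gamma c_\Lambda=\pm c_{\gamma\Lambda},\qquad\text{and}\qquad\gamma c_\Lambda=\varepsilon_\Lambda(\gamma)c_\Lambda\quad\text{if }\gamma\Lambda=\Lambda.
\end{equation}

\begin{Prop}\label{Prop:Many}
Suppose that $J$ is ordinary and that Assumptions \ref{A:Toric}, \ref{A:Monodromy} and \ref{A:Compact} hold. Then there is an $n$ such that $2c_\Lambda\ne0$ in $\CH^2(J_{\Fbar})/\ell^n$ for infinitely many quartic lattices $\Lambda$.
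\end{Prop}
\begin{proof}
Let $L$ be as in Assumption \ref{A:Compact}. After an unramified extension we may assume that $J_L$ has a level $m$ structure and that all endomorphisms of $E$ are defined over $\kappa$. Define $n$ as in Proposition \ref{Prop:NonDivisible}. The group $\Delta(J_0)$ contains the elements of norm one in $\End(E)[1/q]$. These form a cocompact subgroup of $\SL_2(\Q_q)$, because $E$ is supersingular. So $\Delta(J_0)$ is infinite.

In any family of smooth curves over $L$, having a stable model over $\OO_L$ with special fibre $C_0$ is an open condition on $L$-points. Indeed, lift the given model to an $\OO_L$-point of a smooth chart of $\overline{\mathcal M}_3$; nearby curves then lift to points of the same residue disc. Since $\widetilde U\to X$ is \'etale, the Jacobians of the non-hyperelliptic curves with this reduction fill a neighbourhood $\Omega\subset X(L)$ of $J$. Lemma \ref{Lem:Stabiliser} gives infinitely many $\Gamma_L$-stable lattices $\Lambda=\delta\Lambda_0$ with $J_\Lambda\in\Omega$.

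Fix such a $\Lambda$. It is quartic and $\varepsilon_\Lambda$ is trivial on $\Gamma_L$. So there is a finite extension $F'$ of $F$ inside $L$ over which $J_\Lambda$ is the Jacobian of a quartic $C'$, and $C'$ has stable reduction $C_0$ over $\OO_L$. Propositions \ref{Prop:Torsion} and \ref{Prop:NonDivisible} show that $2z_{C'}$ is non-zero modulo $\ell^n$. Finally, $\pi_\Lambda^*$ is injective modulo $\ell^n$, since $\deg\pi_\Lambda$ is prime to $\ell$.
\end{proof}

\section{Signs at a supersingular place}\label{Sec:Signs}

We keep the notation of Section \ref{Sec:Classes}, and study how the characters $\varepsilon_\Lambda$ vary with $\Lambda$. Note that $\varepsilon_{\Lambda_0}$ is trivial.

\subsection{A ramified sign}
Suppose that a quadratic twist of $J$ has good reduction at a place $F\to L$. Then the inertia group of $L$ acts on $V_qJ$ through $\{\pm1\}$, so it fixes every lattice.

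\begin{Assump}\label{A:Supersingular}
There is a place $F\to L$ such that a quadratic twist $A$ of $J_L$ (possibly the trivial one) has good supersingular reduction. Moreover, there are a quartic lattice $\Lambda_1$ and an element $\sigma$ of the inertia group of $L$ with $\varepsilon_{\Lambda_1}(\sigma)=-1$.
\end{Assump}

\begin{Lem}\label{Lem:Existence}
There are a local field $L$ and a non-empty open set of smooth plane quartics over $L$ which satisfy Assumption \ref{A:Supersingular} at $L$.
\end{Lem}
\begin{proof}
The cube of a supersingular elliptic curve gives a closed point $x\in X\setminus U$. Let $Z$ be a component of $X\setminus U$ through $x$. Choose a lattice at the geometric generic point of $Z$ as in Lemma \ref{Lem:Move}. It defines a point of a $q$-power Hecke correspondence $X'$, with finite \'etale projections $h_0,h_1:X'\to X$. The closure $Z'$ of this point is a divisor which surjects onto $Z$ under $h_0$. Choose $x'\in Z'$ over $x$.

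On $U'=h_0^{-1}(U)\cap h_1^{-1}(U)$, consider the product $\varepsilon$ of the quadratic characters defined by the covers $h_0^*\widetilde U$ and $h_1^*\widetilde U$. The first cover is ramified along $Z'$ by Lemma \ref{Lem:Branch}, and the second is \'etale at the generic point of $Z'$. Hence $\varepsilon$ is ramified along $Z'$.

We now use the following result of Kerz--Schmidt \cite[Lemma 2.4]{KS}. Let $S$ be the spectrum of a normal excellent local ring, and consider an \'etale Galois cover of prime degree of a dense open $S'\subset S$. If the cover is ramified along a prime divisor of $S$, then there is an integral one-dimensional closed subscheme of $S$, meeting $S'$, over whose normalisation the cover is ramified. We apply this to the local ring of $X'$ at $x'$ and complete. This gives a local field $L$ and a point of $X'(\OO_L)\cap U'(L)$ which reduces to $x'$ and on which $\varepsilon$ is ramified.

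This point consists of a quartic threefold $A$ over $L$ with good supersingular reduction, together with a lattice $\Lambda_1$. The twist of $A$ by $\varepsilon_A$ is the Jacobian $J$ of a plane quartic $C$ over $L$. Then $J_{\Lambda_1}$ is the twist of $A_{\Lambda_1}$ by $\varepsilon_A$, so $\varepsilon_{\Lambda_1}=\varepsilon_A\varepsilon_{A_{\Lambda_1}}=\varepsilon$ is ramified.

If $C'$ is a quartic close to $C$, then the twist of $\Jac(C')$ by $\varepsilon_A$ defines a nearby point of $X(L)$, which lifts to a nearby point of $U'(L)$. That point has the same reduction and the same character $\varepsilon$.
\end{proof}

\subsection{Both signs occur in large orbits}

\begin{Prop}\label{Prop:Mixing}
Suppose that Assumption \ref{A:Supersingular} holds, and let $K'\subset\Sp(V_qJ)$ be a compact open subgroup. For all but finitely many lattices $\Lambda$, the orbit $K'\Lambda$ contains quartic lattices $\Lambda_+$ and $\Lambda_-$ with
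\[
\varepsilon_{\Lambda_+}(\sigma)=1,\qquad\varepsilon_{\Lambda_-}(\sigma)=-1.
\]
\end{Prop}
\begin{proof}
We identify $V_qA$ with $V_qJ$ and put $G=\Sp(V_qJ)$. An unramified extension of $L$ does not change the inertia group. So we may assume that $A$ has a level $m$ structure and that all endomorphisms of its special fibre $A_0$ are defined over $\kappa$. Then $\Gamma_L$ acts on $V_qA$ by scalars and fixes every lattice.

The unitary group of $(\End(A_0)\otimes\Q,\dagger)$ is a form of $\Sp_6$ over $\Q$. It is compact over $\mathbb{R}$, and its group of $\Q_q$-points is $G$. Its $q$-arithmetic subgroup $\Delta(A_0)$ is therefore discrete and cocompact in $G$.

For a quartic lattice $\Lambda$, the characters $\varepsilon_\Lambda$ and $\varepsilon_{A_\Lambda}$ of $\Gamma_L$ differ by the fixed character that twists $J_L$ into $A$. The character attached to a point of $U(L)$ is locally constant. By Lemma \ref{Lem:Stabiliser}, there is a subgroup $\Delta'\subset\Delta(A_0)$ of finite index such that, for $\delta\in\Delta'$ and $i=0,1$, the lattice $\delta\Lambda_i$ is quartic and
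\begin{equation}\label{Eq:Signs}
\varepsilon_{\delta\Lambda_i}(\sigma)=\varepsilon_{\Lambda_i}(\sigma)=(-1)^i.
\end{equation}

Let $K\subset G$ be the stabiliser of $\Lambda_0$ and write $\Lambda_i=g_i\Lambda_0$. The Howe--Moore theorem \cite{HM} says that the matrix coefficients of a unitary representation of $G$ without invariant vectors vanish at infinity. So the action of $G$ on the probability space $\Delta'\backslash G$ is mixing. In particular, for $g$ outside a compact set, $\Delta'K'g$ meets both $\Delta'g_0K$ and $\Delta'g_1K$. For $\Lambda=g\Lambda_0$ this means that $K'\Lambda$ meets both $\Delta'\Lambda_0$ and $\Delta'\Lambda_1$, and we conclude by \eqref{Eq:Signs}.
\end{proof}

\section{Main theorems}\label{Sec:Main}

We first prove a criterion over an arbitrary field, and then check its hypotheses in the situations of Theorems \ref{Thm:Generic} and \ref{Thm:Global}.

\subsection{The general criterion}

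\begin{Thm}\label{Thm:Criterion}
Let $\ell$ be a prime and let $q\neq p,\ell$ be another prime. Let $C$ be a smooth plane quartic over a field $F$ of characteristic $p$, with ordinary Jacobian $J$. Suppose that Assumptions \ref{A:Toric}, \ref{A:Monodromy}, \ref{A:Compact} and \ref{A:Supersingular} hold, and that the image of $\Gamma_F$ in $\GL(V_qJ)$ contains an open subgroup of $\Sp(V_qJ)$. Then $\CH^2(J_{\Fbar})/\ell$ is infinite.
\end{Thm}
\begin{proof}
Let $n$ be as in Proposition \ref{Prop:Many}, and suppose that $\CH^2(J_{\Fbar})/\ell$ is finite. Then $\CH^2(J_{\Fbar})/\ell^n$ is finite, so an open subgroup $\Gamma'\subset\Gamma_F$ acts trivially on it. The image of $\Gamma'$ in $\GL(V_qJ)$ contains a compact open subgroup $K'$ of $\Sp(V_qJ)$.

By Proposition \ref{Prop:Many} we can choose a quartic lattice $\Lambda$ with $2c_\Lambda\ne0$ that is not among the finitely many exceptions in Proposition \ref{Prop:Mixing}. The lattices $\Lambda_\pm$ lie in the $\Gamma'$-orbit of $\Lambda$. By the first formula of \eqref{Eq:Equivariance}, both $c_{\Lambda_+}$ and $c_{\Lambda_-}$ are equal to $c_\Lambda$ up to sign. By the second formula, $\sigma$ fixes $c_{\Lambda_+}$ and negates $c_{\Lambda_-}$. Hence $c_\Lambda=\sigma c_\Lambda=-c_\Lambda$, a contradiction.
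\end{proof}

\subsection{Checking the assumptions}
Let $W\subset\mathbb{A}^{15}_{\fp}$ be the open set of ternary quartic forms that define a smooth ordinary curve.

\begin{Lem}\label{Lem:Local}
For each of Assumptions \ref{A:Toric}, \ref{A:Compact} and \ref{A:Supersingular}, there are local fields $L$, of arbitrarily large residue degree, such that the assumption holds at $L$ on a non-empty open subset of $W(L)$.
\end{Lem}
\begin{proof}
Each condition is preserved by unramified extensions, and $W(L)$ is open and dense in $L^{15}$. So in each case it suffices to exhibit an open condition on smooth quartics that can be satisfied over some local field. Assumption \ref{A:Supersingular} was treated in Lemma \ref{Lem:Existence}.

For Assumption \ref{A:Toric}, identify two general pairs of points on an ordinary elliptic curve over $\fpbar$. The result is an irreducible non-hyperelliptic stable curve of genus three, which its dualising sheaf embeds as a plane quartic. Every smooth quartic that reduces to this one satisfies the assumption.

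For Assumption \ref{A:Compact}, take an ordinary curve $D$ of genus two over $\fpbar$, with a Weierstrass point $w$. The points $[y-w]$ generate the torsion group $B(\fpbar)$, which has elements of arbitrarily large $\ell$-power order, also when $\ell=p$. So some $y$ has the required property. Glue on a supersingular elliptic curve, and descend the resulting curve $C_0$ to a finite field $\kappa$. As $\overline{\mathcal M}_3$ is smooth, $C_0$ deforms over $\kappa[\![\varpi]\!]$ to a curve with smooth non-hyperelliptic generic fibre. We saw in the proof of Proposition \ref{Prop:Many} that having stable reduction $C_0$ is an open condition.
\end{proof}

\subsubsection{Monodromy}\label{Sec:Universal}
The geometric monodromy group of the generic curve of genus three on the Tate module of its Jacobian is $\Sp_6(\Z_r)$ for every prime $r\ne p$, and is $\GL_3(\Z_p)$ for $r=p$; see \cite{Ekedahl,AP}. For $r=p$ this is the irreducibility of the Igusa tower over the ordinary locus of $\mathcal{M}_3$; compare \cite[V.7]{FC}. The map $W\to\mathcal{M}_3$ is smooth and dominant with geometrically connected generic fibre, so the universal quartic over $W$ has the same geometric monodromy. We write $\Pi_r$ for the image of the arithmetic fundamental group of $W$ in the automorphism group of the $r$-adic Tate module.

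\begin{proof}[Proof of Theorem \ref{Thm:Generic}]
Let $F$ be the function field of $W$ and let $C$ be the generic quartic. Given $\ell$, choose $q\ne p,\ell$. The monodromy hypotheses of Theorem \ref{Thm:Criterion} hold by \ref{Sec:Universal}. Every non-empty open subset of $W(L)$ contains a point whose coordinates are algebraically independent over $\fp$, and such a point is a place $F\to L$. So the other three assumptions hold by Lemma \ref{Lem:Local}, and $\CH^2(J_{\Fbar})/\ell$ is infinite.

Any very general $A$ becomes isomorphic to $J_{\Fbar}$ over a common algebraically closed extension field. Chow groups modulo $\ell$ do not change under extensions of algebraically closed fields \cite{Lecomte}. The argument is valid for $\ell=p$: injectivity follows by specialisation, and surjectivity holds because every cycle is algebraically equivalent to one defined over the smaller field.
\end{proof}

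\begin{proof}[Proof of Theorem \ref{Thm:Global}]
Choose a prime $q\notin\Sigma\cup\{p\}$. We impose finitely many local conditions on a point $C\in W(F)$.

\textbf{Step 1: Reduction types.} The field $F=\fp(t)$ has completions of every residue degree. By Lemma \ref{Lem:Local}, there are non-empty open conditions at distinct completions of $F$ which imply Assumptions \ref{A:Toric} and \ref{A:Supersingular}, and Assumption \ref{A:Compact} for each $\ell\in\Sigma$.

\textbf{Step 2: Monodromy.} Let $r\in\Sigma\cup\{q\}$. The compact $r$-adic Lie group $\Pi_r$ has open Frattini subgroup $\Phi_r$, see \cite[\S10.6]{Serre}. By the Chebotarev density theorem, each conjugacy class of $\Pi_r/\Phi_r$ is the Frobenius class of closed points of $W$ of arbitrarily large degree. For each class choose such a point $u$, and a completion of $F$, not yet used, whose residue field is that of $u$. We require $C$ to reduce to $u$ there. The image of $\Gamma_F$ in $\Pi_r/\Phi_r$ then meets every conjugacy class, so it is the whole group by Jordan's lemma. Hence $\Gamma_F$ surjects onto $\Pi_r$.

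By weak approximation, some $C\in W(F)$ satisfies all these conditions. Theorem \ref{Thm:Criterion} applies to it for every $\ell\in\Sigma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Intro}]
Algebraically trivial cycles form a divisible group, and cycles modulo numerical equivalence form a finitely generated group. So $\operatorname{Griff}^2(A)/p$ is infinite. By divisibility again, $\operatorname{Griff}^2(A)[p^\infty]$ is a quotient of $\CH^2(A)[p^\infty]$. It is thus of cofinite type, and finite modulo $p$. This proves (1).

For (2) we use the exact sequence
\[
H^3_{\mathrm{nr}}(A,\Z/p(2))\to\CH^2(A)/p\to H^4(A,\Z/p(2)),
\]
see \cite{Kahn}. The last group is finite by Section \ref{Sec:Cohomology}.

For (3), write $E^{d-3}=E^{i-2}\times E^{d-1-i}$. The map $Z\mapsto Z\times0\times E^{d-1-i}$ from $\CH^2(A)$ to $\CH^i(A\times E^{d-3})$ is split injective. A left inverse is given by restricting to $A\times E^{i-2}\times0$ and pushing forward to $A$.
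\end{proof}

\subsection{A question}
Our argument uses a place of bad reduction and maximal monodromy. We do not know whether either is needed.

\begin{Question}
Let $A$ be an ordinary abelian threefold over an algebraically closed field of characteristic $p$, and suppose that $A$ cannot be defined over $\fpbar$. Is $\CH^2(A)/p$ infinite?
\end{Question}

\begin{thebibliography}{99}

\bibitem{AP} J. Achter and R. Pries, \emph{Monodromy of the $p$-rank strata of the moduli space of curves}, Int. Math. Res. Not. (2008).

\bibitem{BE} S. Bloch and H. Esnault, \emph{The coniveau filtration and non-divisibility for algebraic cycles}, Math. Ann. 304 (1996).

\bibitem{BK} S. Bloch and K. Kato, \emph{$p$-adic \'etale cohomology}, Publ. Math. IH\'ES 63 (1986).

\bibitem{BST} J. Buhler, C. Schoen and J. Top, \emph{Cycles, $L$-functions and triple products of elliptic curves}, J. Reine Angew. Math. 492 (1997).

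\bibitem{Ceresa} G. Ceresa, \emph{$C$ is not algebraically equivalent to $C^-$ in its Jacobian}, Ann. of Math. 117 (1983).

\bibitem{Chai} C.-L. Chai, \emph{Every ordinary symplectic isogeny class in positive characteristic is dense in the moduli}, Invent. Math. 121 (1995).

\bibitem{CT} J.-L. Colliot-Th\'el\`ene, \emph{Exposant et indice d'alg\`ebres simples centrales non ramifi\'ees}, with an appendix by O. Gabber, Enseign. Math. 48 (2002).

\bibitem{Diaz} H. Diaz, \emph{On the unramified cohomology of certain quotient varieties}, Math. Z. 296 (2020).

\bibitem{Ekedahl} T. Ekedahl, \emph{The action of monodromy on torsion points of Jacobians}, in: Arithmetic algebraic geometry (Texel, 1989), Progr. Math. 89, Birkh\"auser, 1991.

\bibitem{Fakhruddin} N. Fakhruddin, \emph{Algebraic cycles on generic abelian varieties}, Compositio Math. 100 (1996).

\bibitem{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

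\bibitem{Fulton} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem{GL} T. Geisser and M. Levine, \emph{The $K$-theory of fields in characteristic $p$}, Invent. Math. 139 (2000).

\bibitem{Hida} H. Hida, \emph{Irreducibility of the Igusa tower}, Acta Math. Sin. (Engl. Ser.) 25 (2009).

\bibitem{HM} R. Howe and C. Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. 32 (1979).

\bibitem{IR} L. Illusie and M. Raynaud, \emph{Les suites spectrales associ\'ees au complexe de de Rham--Witt}, Publ. Math. IH\'ES 57 (1983).

\bibitem{Kahn} B. Kahn, \emph{Classes de cycles motiviques \'etales}, Algebra Number Theory 6 (2012).

\bibitem{Kato} K. Kato, \emph{Galois cohomology of complete discrete valuation fields}, in: Algebraic $K$-theory, Part II, Lecture Notes in Math. 967, Springer, 1982.

\bibitem{Katz} N. Katz, \emph{Serre--Tate local moduli}, in: Surfaces alg\'ebriques, Lecture Notes in Math. 868, Springer, 1981.

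\bibitem{KS} M. Kerz and A. Schmidt, \emph{On different notions of tameness in arithmetic geometry}, Math. Ann. 346 (2010).

\bibitem{Lauter} K. Lauter, \emph{Geometric methods for improving the upper bounds on the number of rational points on algebraic curves over finite fields}, with an appendix by J.-P. Serre, J. Algebraic Geom. 10 (2001).

\bibitem{Lecomte} F. Lecomte, \emph{Rigidit\'e des groupes de Chow}, Duke Math. J. 53 (1986).

\bibitem{Nori} M. Nori, \emph{Cycles on the generic abelian threefold}, Proc. Indian Acad. Sci. Math. Sci. 99 (1989).

\bibitem{OS} F. Oort and J. Steenbrink, \emph{The local Torelli problem for algebraic curves}, in: Journ\'ees de g\'eom\'etrie alg\'ebrique d'Angers, Sijthoff \& Noordhoff, 1980.

\bibitem{OU} F. Oort and K. Ueno, \emph{Principally polarized abelian varieties of dimension two or three are Jacobian varieties}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 20 (1973).

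\bibitem{RS} A. Rosenschon and V. Srinivas, \emph{The Griffiths group of the generic abelian 3-fold}, in: Cycles, motives and Shimura varieties, Tata Inst. Fund. Res., 2010.

\bibitem{Scavia} F. Scavia, \emph{Varieties over $\overline{\Q}$ with infinite Chow groups modulo almost all primes}, J. Lond. Math. Soc. 110 (2024).

\bibitem{Schoen} C. Schoen, \emph{Complex varieties for which the Chow group mod $n$ is not finite}, J. Algebraic Geom. 11 (2002).

\bibitem{Serre} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, Vieweg, 1989.

\bibitem{Soule} C. Soul\'e, \emph{Groupes de Chow et $K$-th\'eorie de vari\'et\'es sur un corps fini}, Math. Ann. 268 (1984).

\bibitem{Totaro} B. Totaro, \emph{Complex varieties with infinite Chow groups modulo 2}, Ann. of Math. 183 (2016).

\end{thebibliography}

\end{document}
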